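# Borsuk's number is at most $1.153^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for all large $n$, every bounded subset of $\mathbb R^n$ of positive diameter can be partitioned into at most $1.153^n$ parts of smaller diameter. The classical bound of Schramm and of Bourgain and Lindenstrauss has base $\sqrt{3/2}=1.2247\ldots$. The new base lies below the limits of both of their reductions. In particular, Borsuk's number is exponentially smaller than Grünbaum's ball-covering number.

## 1. Introduction

Let $f(n)$ be the least number such that every set of diameter $1$ in $\mathbb R^n$ can be partitioned into at most $f(n)$ parts of smaller diameter. Let $g_n$ be the least number of balls of diameter $1$ that suffice to cover every such set.

### Previous results

Kahn and Kalai [KK] proved $f(n)\ge 1.2^{\sqrt n}$ for large $n$. The best lower bounds still have the form $c^{\sqrt n}$ (see [PM]). Schramm [S] and Bourgain and Lindenstrauss [BL] proved
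$$f(n)\le\big(\sqrt{3/2}+o(1)\big)^n .$$
Kalai [K, §3.1] posed the problem of proving $f(n)\le C^n$ for some $C<\sqrt{3/2}$. Each of the two classical reductions has a limit that it cannot pass.

* Schramm's bound is, up to subexponential factors, the reciprocal of the least measure of the polar of a spherical set of diameter $\pi/3$. A cap of radius $\pi/6$ shows that this cannot give a base below $2/\sqrt3=1.1547\ldots$. Schramm observed that the base $2/\sqrt3$ would follow if caps essentially minimized volume among spherical sets of constant width (see [K, §3.2]).
* Bourgain and Lindenstrauss cover by balls. Arman, Bondarenko, Prymak and Radchenko [ABPR1] proved $g_n\ge(1.160235\ldots-o(1))^n$, so this cannot give a base below $1.1602$.

The recent papers [PM, T] still quote $\sqrt{3/2}$ as the asymptotic bound. However, [ABPR2] cites two AI-originated notes [N1, N2] whose titles announce improvements. I have not had access to these notes and do not know their constants. I therefore claim no priority for the mere existence of a base below $\sqrt{3/2}$. The following theorem solves Kalai's problem with a bound stronger than any that either reduction above can yield.

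### The new result

**Theorem 1.** Let $C>(196/111)^{1/4}=1.1527\ldots$. There are $\theta<1$ and $n_0$, depending only on $C$, such that for $n\ge n_0$ every set of diameter $1$ in $\mathbb R^n$ can be partitioned into at most $C^n$ parts of diameter at most $\theta$.

In particular, for all large $n$,
$$f(n)\le 1.153^n<(4/3)^{n/2},\qquad\text{and, by [ABPR1],}\qquad f(n)\le 0.994^n\,g_n .$$
So the bound that Schramm obtained conditionally holds unconditionally, with exponential room to spare. The theorem does not decide whether $f(n)$ grows exponentially.

### Method

We start from the idea that Bondarenko, Prymak and Radchenko [BPR], following Schramm and Bezdek–Kiss, used to X-ray bodies of constant width. The diameters issuing from a point make angles at most $\pi/3$ with each other, so their polar cone is large. A single direction takes care of all points whose polar cones contain it. It is therefore enough to find a small set of directions meeting every polar cone.

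In Borsuk's problem we may first cut the set into a bounded number of pieces and forget the diameters joining different pieces. We show that after a suitable cut, all polar cones are exponentially larger than in the worst case.

If no such cut exists, there is a stationary random walk along near-diameters whose steps correlate strongly with independent Gaussian vectors. Sections 2 and 3 show that such a walk contradicts the diameter bound. Section 4 relates walks to polar cones, and Section 5 completes the proof. Following walks in a graph when Gaussian rounding fails is an idea familiar from approximate graph colouring [ACC].

### Standard tools

A *Gaussian* means a standard Gaussian vector in $\mathbb R^n$. Besides Itô calculus, we use the following facts.

**(A)** Gaussian measure is log-concave [P].

**(B)** Let $\nu$ be a finitely supported probability measure and $G$ a Gaussian. There is a convex function $\psi$ such that $\nabla\psi(G)$ has law $\nu$. This coupling maximizes $\mathbb E\langle G,y\rangle$ among all couplings with $y\sim\nu$ (Brenier [B], McCann [M]).

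**(C)** A square-integrable, possibly vector-valued, function of a Gaussian has an orthogonal Hermite expansion $F=\sum_kF_k$. It satisfies $F_k(-G)=(-1)^kF_k(G)$. The derivative $\nabla F_k$ has Hermite degree $k-1$, and $\mathbb E\|\nabla F_k\|_{HS}^2=k\,\mathbb E|F_k|^2$.

For independent Gaussians $G_0,G,G'$ and $c^2+d^2\le1$, put
$$T_{c,d}F=\mathbb E_{G'}\,F\big(cG_0+dG+\sqrt{1-c^2-d^2}\,G'\big).$$
Then
$$T_{c,d}F_k=\sum_{j=0}^k\binom kj^{1/2}c^{k-j}d^{\,j}\,F_k^{(j)}(G_0,G).$$
Here $F_k\mapsto F_k^{(j)}$ is a linear isometry that does not depend on $c,d$. The function $F_k^{(j)}$ has Hermite degree $k-j$ in $G_0$ and $j$ in $G$. Also $F_k^{(0)}=F_k(G_0)$ and $F_k^{(k)}=F_k(G)$. This is the binomial formula for Wick powers (see [J]).

## 2. A Gaussian inequality for diametral pairs

Throughout, $0<\eta\le1/100$. Call a pair $(x,y)$ of random vectors in $\mathbb R^n$ **$\eta$-diametral** if

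* $x$ and $y$ have the same law $\mu$, supported on a finite set of diameter at most $\sqrt2$;
* $\mathbb E|x-y|^2\ge2-2\eta$.

We translate so that $\mathbb Ex=0$, and put $t=1-\mathbb E|x|^2$. Expanding squared distances gives
$$\mathbb E\langle x',x''\rangle\ge-t\quad\text{for every coupling of }x'\sim\mu\text{ and }x''\sim\mu,\tag{1}$$
$$\mathbb E\langle x,y\rangle\le-t+\eta.\tag{2}$$
The independent coupling in (1) shows that $t\ge0$.

**Proposition 2.** Let $(x,y)$ be a centred $\eta$-diametral pair. Let $G$ be a Gaussian on the same probability space, independent of $x$, and put $w=n^{-1/2}\,\mathbb E\langle G,y\rangle$. Then
$$2.7\,w^2\le1+\frac t2+\mathbb E\big|\mathbb E[y\mid x]\big|^2+2.1\,\eta .$$

**Proof.** Replacing $G$ by $-G$ if necessary, assume $w\ge0$.

*Step 1: two steps of a chain.* For each $v$ in the support of $\mu$, let $X(\cdot,v)$ be the map given by (B) for the conditional law of $y$ given $x=v$. Take independent $x_-\sim\mu$ and Gaussians $G_0,G$, and redefine
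$$x=X(G_0,x_-),\qquad y=X(G,x).$$
The law of $(x,y)$ is unchanged. By (B), we now have $\mathbb E\langle G,y\rangle\ge w\sqrt n$.

Write $X(G,v)=p(G)+q(G,v)$, where $p=\int X(\cdot,v)\,d\mu(v)$. Let $p_k,q_k$ be the Hermite components in the Gaussian variable, and put
$$a_k=\mathbb E|p_k(G)|^2,\qquad b_k=\mathbb E|q_k(G,x)|^2 .$$
Each $q_k$ has $\mu$-mean zero in its second variable. Orthogonality and Cauchy–Schwarz give
$$a_0=0,\qquad a_1\ge w^2,\qquad b_0=\mathbb E\big|\mathbb E[y\mid x]\big|^2,\qquad\sum_k(a_k+b_k)=1-t.\tag{3}$$

*Step 2: convexity.* The map $p$ is the gradient of a convex function. So is the smooth map $T_{r,0}\,p=\sum_k r^kp_k$ for $0<r<1$. Its Jacobian $D$ is therefore positive semidefinite, and $\mathbb E\operatorname{tr}\big(D(G_0)D(-G_0)\big)\ge0$. Taking $r^2=0.8$ and using (C), we obtain
$$\sum_{k\ge1}k(-0.8)^{k-1}a_k\ge0.\tag{4}$$

*Step 3: a test vector.* Put
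$$T_0=T_{1,0},\qquad T_1=T_{0.8,\,-0.4},\qquad T_2=T_{-0.4,\,-0.8}.$$
When these operators act on $X$ or $q$, the second argument is $x_-$.

The vector $X(\tilde G,\tilde x)$ has law $\mu$ whenever $\tilde G$ is a Gaussian independent of $\tilde x\sim\mu$. Take $\tilde x$ to be either a new independent sample or $x_-$. Then (1) shows that each of
$$\mathbb E\langle y,T_1p\rangle,\qquad\mathbb E\langle y,T_2p\rangle,\qquad\mathbb E\langle y,T_1X\rangle$$
is at least $-t$. Define
$$\begin{aligned}Z&=0.8\,T_1p+1.3\,T_2p+1.5\,T_1X-2.1\,x\\&=(2.3\,T_1+1.3\,T_2-2.1\,T_0)p+(1.5\,T_1-2.1\,T_0)q .\end{aligned}$$
Using also (2), we get
$$\mathbb E\langle y,Z\rangle\ge-1.5\,t-2.1\,\eta.\tag{5}$$

By (C), $Z=\sum_{k}\sum_{j\le k}\big(\alpha_{kj}p_k^{(j)}+\beta_{kj}q_k^{(j)}\big)$, where all terms are mutually orthogonal and
$$\alpha_{kj}=\binom kj^{1/2}\Big(2.3\,(0.8)^{k-j}(-0.4)^j+1.3\,(-0.4)^{k-j}(-0.8)^j\Big)-2.1\cdot\mathbf 1_{j=0},$$
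$$\beta_{kj}=1.5\binom kj^{1/2}(0.8)^{k-j}(-0.4)^j-2.1\cdot\mathbf 1_{j=0}.$$

Now expand $y=p(G)+\sum_jq_j(G,x)$. The first term contributes
$$\mathbb E\langle p(G),Z\rangle=\sum_{k\ge1}\alpha_{kk}a_k .$$
The vector $q_j(G,x)$ has Hermite degree $j$ in $G$. It is also orthogonal to every function of $G$ alone, in particular to $p_j^{(j)}$. So for any $\ell_j>0$, the inequality $\langle u,v\rangle\le|u|^2/(4\ell_j)+\ell_j|v|^2$ gives
$$\mathbb E\langle q_j(G,x),Z\rangle\le\frac{b_j}{4\ell_j}+\ell_j\Big(\sum_{k>j}\alpha_{kj}^2a_k+\sum_{k\ge j}\beta_{kj}^2b_k\Big).$$
Choose
$$\ell_0=0.128,\qquad\ell_j=\frac{1+0.3j}4\quad(j\ge1).$$
Insert these bounds into (5) and add $0.181$ times (4). The result is
$$0\le1.5\,t+2.1\,\eta+\sum_{k\ge1}\mathcal A_ka_k+\sum_{k\ge0}\mathcal B_kb_k,\tag{6}$$
where
$$\mathcal A_k=\alpha_{kk}+0.181\,k(-0.8)^{k-1}+\sum_{j<k}\ell_j\alpha_{kj}^2,\qquad\mathcal B_k=\frac1{4\ell_k}+\sum_{j\le k}\ell_j\beta_{kj}^2 .$$

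We claim that
$$\mathcal A_1\le-1.7,\qquad\mathcal A_k\le1\ \ (k\ge2),\qquad\mathcal B_0\le2,\qquad\mathcal B_k\le1\ \ (k\ge1).\tag{7}$$
Given (7), relations (6) and (3) yield
$$0\le1.5\,t+2.1\,\eta+(1-t)+b_0-2.7\,a_1,$$
which proves the proposition.

*Step 4: verification of (7).* Put $z=0.8^k$. The binomial theorem gives
$$\sum_{j=1}^k\ell_j\binom kj0.64^{k-j}\,0.16^j=\tfrac14(z-z^2)+0.015\,kz,\tag{8}$$
$$\sum_{j=1}^{k-1}\ell_j\binom kj0.16^{k-j}\,0.64^j\le\tfrac14(z-z^2)+0.06\,kz.\tag{9}$$

We have $\mathcal B_0=1.953125+0.04608<2$. For $k\ge1$, (8) gives
$$\mathcal B_k=\frac1{1+0.3k}+0.56448+(0.03375\,k-0.2439)z-0.2745\,z^2 .$$
For $k=1,2,3,4$ this is less than $0.990,\ 0.965,\ 0.946,\ 0.929$ respectively. For $k\ge5$ the first term is at most $0.4$, and the third is at most $0.034\max_k(k-7)0.8^k<0.012$. So $\mathcal B_k<0.98$ for $k\ge5$.

For $\mathcal A_1,\dots,\mathcal A_4$, direct substitution gives the following table. The last two columns are upper bounds.

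| $k$ | $\alpha_{kk}$ | $0.181\,k(-0.8)^{k-1}$ | $\alpha_{k0}^2,\dots,\alpha_{k,k-1}^2$ | $\mathcal A_k$ |
|---|---|---|---|---|
| 1 | $-1.96$ | $0.181$ | $0.6084$ | $-1.7011$ |
| 2 | $1.2$ | $-0.2896$ | $0.1764,\ 0.2048$ | $0.9996$ |
| 3 | $-0.8128$ | $0.34752$ | $1.012,\ 1.711,\ 0.005$ | $0.223$ |
| 4 | $0.59136$ | $-0.370688$ | $1.265,\ 0.655,\ 0.816,\ 0.089$ | $0.965$ |

For $k\ge5$ we use three estimates.

* We have $\alpha_{kk}+0.181\,k(-0.8)^{k-1}\le(0.22625\,k-1.3)z$. For odd $k$ this is immediate. For even $k\ge6$ the left side is negative and the right side is positive.
* Since $0.4^k\le z/32$, we have $|\alpha_{k0}|\le2.1-2.25\,z$.
* When the squares in $\sum_{0<j<k}\ell_j\alpha_{kj}^2$ are expanded, the cross terms sum to a positive multiple of
$$\sum_{0<j<k}\binom kj(-1)^{k-j}(1+0.3j)=-\big((-1)^k+1+0.3k\big)<0 .$$
By (8) and (9), the other terms sum to at most $1.745(z-z^2)+0.18075\,kz$.

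Together these give
$$\mathcal A_k\le0.565+(0.41\,k-0.76)z-z^2 .$$
For $k=5,6,7,8$ the right side is less than $0.89,\ 0.95,\ 0.97,\ 0.97$ respectively. For $k\ge9$ the middle term is decreasing in $k$ and less than $0.4$. This proves (7). ∎

## 3. A Brownian version

Put
$$c_0=\frac14\log\frac{196}{111}.$$
Let $B=(B_s)_{0\le s\le1}$ be a standard Brownian motion in $\mathbb R^n$, with natural filtration $(\mathcal F_s)$.

**Proposition 3.** Let $\xi$ be a finitely valued random variable independent of $B$. Let $(x,y)$ be an $\eta$-diametral pair in which $x$ is a function of $\xi$ and $y$ is a function of $(\xi,B)$. Put $y_s=\mathbb E[y\mid\xi,\mathcal F_s]$. Then for every $\lambda>0$,
$$J:=\frac\lambda{\sqrt n}\,\mathbb E\langle B_1,y\rangle-\frac{\lambda^2}2\int_0^1\mathbb E|y_s-x|^2\,ds\ \le\ c_0+\eta .$$

**Proof.** Translation does not change $J$, so we centre the pair. Put $Q(s)=\mathbb E|y_s-x|^2$ and $Q_0=Q(0)$. By (2) and Jensen's inequality,
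$$Q_0\ge1+t+\mathbb E\big|\mathbb E[y\mid x]\big|^2-2\eta\ge0.98.\tag{10}$$

By the Riesz representation theorem, there is a deterministic scalar function $\varphi\in L^2[0,1]$ such that
$$n^{-1/2}\,\mathbb E\Big\langle y,\int_0^1h\,dB\Big\rangle=\int_0^1h\varphi\,ds\qquad\text{for all }h\in L^2[0,1].$$
Put $W(s)=\int_0^s\varphi^2$ and $W=W(1)$.

*A lower bound for $Q(s)$.* Let $m_s(B)=\mathbb E[y\mid\mathcal F_s]$. Since $\mathbb E[y_s-y_0\mid\mathcal F_s]=m_s$, we have
$$Q(s)-Q_0=\mathbb E|y_s-y_0|^2\ge\mathbb E|m_s|^2 .$$
Split $m_s$ into its even and odd parts $m_s^+,m_s^-$ under $B\mapsto-B$. The odd vector $n^{-1/2}\int_0^s\varphi\,dB$ has squared $L^2$ norm $W(s)$. Its $L^2$ inner product with $m_s$ is also $W(s)$. Hence $\mathbb E|m_s^-|^2\ge W(s)$.

Generate a second copy $y'$ of $y$ from an independent copy of $\xi$ and a Brownian motion that equals $-B$ up to time $s$ and has fresh increments afterwards. By (1),
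$$-t\le\mathbb E\langle y,y'\rangle=\mathbb E\langle m_s(B),m_s(-B)\rangle=\mathbb E|m_s^+|^2-\mathbb E|m_s^-|^2 .$$
Consequently
$$Q(s)\ge Q_0+\max\{W(s),\,2W(s)-t\}.$$

*Integration.* We have $J=\int_0^1(\lambda\varphi-\lambda^2Q/2)\,ds\le\frac12\int_0^1\varphi^2/Q\,ds$. With $\tau=\min(t,W)$, the substitution $u=W(s)$ gives
$$J\le\frac12\int_0^W\frac{du}{Q_0+\max(u,2u-t)}=\frac14\log\frac{(Q_0+\tau)(Q_0+2W-\tau)}{Q_0^2}.\tag{11}$$

If $W=0$ we are done. Otherwise apply Proposition 2 with $G=W^{-1/2}\int_0^1\varphi\,dB$, for which $w^2=W$. Together with (10), it gives
$$2.7\,W+\tau/2\le Q_0+4.1\,\eta .$$
Therefore
$$37(Q_0+\tau)+27(Q_0+2W-\tau)=64\,Q_0+20\,(2.7\,W+\tau/2)\le84\,Q_0(1+\eta).$$
By the arithmetic–geometric mean inequality, the argument of the logarithm in (11) is at most
$$\frac{84^2(1+\eta)^2}{4\cdot37\cdot27}=\frac{196}{111}(1+\eta)^2 .$$
Thus $J\le c_0+\eta$. ∎

## 4. Polar cones

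For a finite nonempty set $U\subset\mathbb R^n$, a Gaussian $G$ and $\lambda>0$, put
$$h_U(z)=\max_{u\in U}\langle z,u\rangle,\qquad\Psi_\lambda(U)=-\frac1n\log\mathbb E\exp\big(-\lambda\sqrt n\,h_U(G)\big).$$
The polar cone of $U$ is $\{h_U\le0\}$. Note that $\Psi_\lambda(U')\le\Psi_\lambda(U)$ whenever $\emptyset\ne U'\subset U$.

The first lemma is an instance of Föllmer's drift construction (see [L]). We include the proof.

**Lemma 4.** For each $U$ and $\lambda$ there is a $U$-valued measurable function $u$ of $B$ such that, with $u_s=\mathbb E[u\mid\mathcal F_s]$,
$$\Psi_\lambda(U)=\frac\lambda{\sqrt n}\,\mathbb E\langle B_1,u\rangle-\frac{\lambda^2}2\int_0^1\mathbb E|u_s|^2\,ds .$$

**Proof.** Let $h=\lambda\sqrt n\,h_U$ and $\Phi(s,z)=-\log\mathbb E\,e^{-h(z+B_{1-s})}$. The function $\Phi$ is continuous on $[0,1]\times\mathbb R^n$. For $s<1$ it is smooth, has uniformly bounded gradient in $z$, and satisfies
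$$\partial_s\Phi+\tfrac12\Delta\Phi=\tfrac12|\nabla\Phi|^2 .$$
Let $R$ be the strong solution of
$$dR_s=dB_s-v_s\,ds,\qquad v_s=\nabla\Phi(s,R_s),\qquad R_0=0 .$$
The drift is bounded. So $R$ extends continuously to $s=1$, and $R_1$ has a density by Girsanov's theorem.

Almost surely, then, $h$ is linear near $R_1$. Hence $v_s\to v_1:=\nabla h(R_1)=\lambda\sqrt n\,u$ as $s\to1$, for some $u\in U$. Differentiating the equation for $\Phi$ and applying Itô's formula gives $dv_s=\nabla^2\Phi\,dB_s$. So $v$ is a bounded martingale, and $v_s=\lambda\sqrt n\,u_s$.

Itô's formula for $\Phi(s,R_s)$ gives
$$n\Psi_\lambda(U)=\Phi(0,0)=\mathbb Eh(R_1)+\tfrac12\int_0^1\mathbb E|v_s|^2ds .$$
Finally, by homogeneity of $h$ and the martingale property,
$$\mathbb Eh(R_1)=\mathbb E\langle R_1,v_1\rangle=\mathbb E\langle B_1,v_1\rangle-\int_0^1\mathbb E|v_s|^2ds .$$
Combine the last two identities and divide by $n$. ∎

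Let $\Lambda=\eta\mathbb Z\cap(0,39]$.

**Lemma 5.** Suppose that $|u|^2\le2$ and $\langle u,u'\rangle\ge1/2$ for all $u,u'\in U$. If $0\le c\le1$ and $\Psi_\lambda(U)\le c$ for all $\lambda\in\Lambda$, then
$$\mathbb P\big(h_U(G)<0\big)\ge\frac\eta{78}\,e^{-(c+320\eta)n}.$$

**Proof.** Let $F(r)=\mathbb P(h_U(G)\le r\sqrt n)$. This function is nondecreasing, and it is log-concave by (A). Also $F(0)=\mathbb P(h_U(G)<0)$.

Fix $u_*\in U$ and put $a=-6\sqrt n\,u_*$. On the ball of radius $\sqrt{2n}$ about $a$ we have $h_U\le-\sqrt n$. The centred ball of that radius has Gaussian measure at least $1/2$. Translating a symmetric set by $a$ multiplies its measure by at least $e^{-|a|^2/2}$. Hence $F(-1)\ge\frac12e^{-36n}\ge e^{-37n}$.

A supporting line to $\log F$ at $0$ now gives $\lambda_0\in[0,37]$ such that
$$F(r)\le F(0)\,e^{n\lambda_0r}\qquad\text{for all }r.$$
For $r\le0$ we also have $F(r)\le\mathbb P(\langle G,u_*\rangle\le r\sqrt n)\le e^{-nr^2/4}$.

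Choose $\lambda\in\Lambda$ with $\eta\le\lambda-\lambda_0\le2\eta$. Use the first bound on $F$ for $r\ge-160$ and the second for $r<-160$. This gives
$$e^{-cn}\le e^{-n\Psi_\lambda(U)}=\lambda n\int_{\mathbb R}F(r)e^{-\lambda nr}dr\le\frac{39}\eta\,F(0)\,e^{320\eta n}+39\,e^{-160n}.$$
The last term is at most $\frac12e^{-cn}$, and the lemma follows. ∎

## 5. Proof of Theorem 1

Let $V\subset\mathbb R^n$ be a finite set of diameter at most $\sqrt2$. Call $v,v'\in V$ *adjacent* if $|v-v'|^2\ge2-\eta$. For $P\subset V$ and $v\in P$, put
$$U_P(v)=\{v'-v:\ v'\in P\text{ is adjacent to }v\}.$$
This set plays the role of the Gauss image in [BPR]. Any $u,u'\in U_P(v)$ satisfy $|u-u'|^2\le2$, so $\langle u,u'\rangle\ge1-\eta$. Thus the geometric hypotheses of Lemma 5 hold. We set $\Psi_\lambda(\emptyset)=-\infty$.

**Lemma 6.** There is a number $M$, depending only on $\eta$, such that $V$ can be partitioned into at most $M$ pieces $P$ satisfying
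$$\Psi_\lambda(U_P(v))\le c_0+2\eta\qquad\text{for all }v\in P\text{ and all }\lambda\in\Lambda .$$

**Proof.** Put $c_1=c_0+2\eta<1$ and $L=\lceil1600/\eta\rceil$. Fix $\lambda\in\Lambda$ and define
$$V_0=V,\qquad V_{i+1}=\{v\in V_i:\ \Psi_\lambda(U_{V_i}(v))>c_1\}.$$

We claim that $V_L=\emptyset$. Suppose instead that $v_*\in V_L$. Define a Markov chain on the finite set $\{(i,v):0\le i\le L,\ v\in V_i\}$, with each step driven by an independent Brownian motion $B$, as follows.

* From $(i,v)$ with $i\ge1$, move to $(i-1,\,v+u(B))$, where $u$ is given by Lemma 4 for the set $U_{V_{i-1}}(v)$.
* From $(0,v)$, move to $(L,v_*)$.

Let $\xi$ be a state drawn from a stationary distribution. Let $x$ be its point of $V$, and let $y$ be the point reached after one step. Then $x$ and $y$ have the same law.

The index $i$ moves cyclically, so under $\xi$ it is uniform on $\{0,\dots,L\}$. Hence
$$\mathbb E|x-y|^2\ge(2-\eta)\frac L{L+1}\ge2-2\eta,$$
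and Proposition 3 applies.

We compute the quantity $J$ of that proposition by conditioning on $\xi$. By Lemma 4, a state $(i,v)$ with $i\ge1$ contributes $\Psi_\lambda(U_{V_{i-1}}(v))>c_1$. A state $(0,v)$ contributes $-\lambda^2|v-v_*|^2/2\ge-39^2$. Therefore
$$J\ge c_1-\frac{c_1+39^2}{L+1}>c_0+\eta .$$
This contradicts Proposition 3 and proves the claim.

So the $L$ sets $V_i\setminus V_{i+1}$, $0\le i<L$, partition $V$. By monotonicity of $\Psi_\lambda$, every subset of one of them satisfies the required inequality for this $\lambda$. The common refinement of these partitions over all $\lambda\in\Lambda$ has at most $M=L^{|\Lambda|}$ pieces. ∎

**Proof of Theorem 1.** Choose $\eta\le1/100$ with $c_0+322\eta<\log C$. After scaling, let $S\subset\mathbb R^n$ have diameter $\sqrt2$. Let $V$ be a maximal $(\eta/10)$-separated subset of $S$. Comparing volumes gives $|V|\le(1+30/\eta)^n$.

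Partition $V$ by Lemma 6, and fix a piece $P$. For $z\in\mathbb R^n$, put
$$I(z)=\{v\in P:\ \langle z,u\rangle<0\text{ for all }u\in U_P(v)\}.$$
No two points of $I(z)$ are adjacent, since $\langle z,v'-v\rangle$ and $\langle z,v-v'\rangle$ cannot both be negative.

By Lemma 5, every $v\in P$ lies in $I(G)$ with probability at least
$$\rho=\frac\eta{78}\,e^{-(c_0+322\eta)n}.$$
If $U_P(v)$ is empty, the probability is $1$.

Take $N=\lceil\rho^{-1}(1+\log|V|)\rceil$ independent Gaussians $G_1,\dots,G_N$. The probability that the sets $I(G_i)$ fail to cover $P$ is at most $|V|e^{-\rho N}<1$. Doing this for every piece, we partition $V$ into at most $MN$ classes, each of diameter at most $\sqrt{2-\eta}$.

Assign each point of $S$ to the class of a nearest point of $V$. The resulting parts have diameter at most
$$\sqrt{2-\eta}+\frac\eta5=:\theta\sqrt2,$$
and $\theta<1$. Finally, $MN=O_\eta(n)\,e^{(c_0+322\eta)n}$, which is at most $C^n$ for all large $n$. ∎
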